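\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbf Q}
\def\ve{\varepsilon}
\def\vp{\varphi}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Feller diffusions in higher dimensions]{Feller diffusions in higher dimensions:\\ limits of Kolmogorov operators and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

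\keywords{Feller diffusion, infinitesimal generator, Kolmogorov operator, mixed topology, factor of a Markov process, time change, martingale dimension}
\subjclass[2020]{Primary: 60J35; 60J60; 47D07. Secondary: 60H15; 54F45}

\begin{abstract}
We study the class of all Feller diffusions on $\R^d$, without any assumption on the domains of their generators. For $d\ge3$ we prove that a conservative Feller process has continuous paths if and only if its generator is a graph limit of smooth, uniformly elliptic Kolmogorov operators $a(\Delta+b\cdot\nabla)$. We then prove that this class is universal. Consider any diffusion on a Polish space whose law depends continuously on the starting point, and any $\sigma$-compact set of starting points. Up to a time change arbitrarily close to the identity, this diffusion is a continuous function of a Feller diffusion on $\R^3$, started in a closed invariant set. The corresponding statement for $\R^2$ is false. On $\R^4$ no time change is needed. These results apply, e.g., to the stochastic 2D Navier--Stokes equations. As a consequence, Feller's reduction of one-dimensional diffusions by scale and speed has no analogue for $d\ge3$: there is a Feller diffusion on $\R^3$ which no change of time and no choice of finitely many coordinates turns into the unique solution of an It\^o equation. Furthermore, the transition semigroups of all the above diffusions, which are $C_0$-semigroups in the mixed topology, can be recovered from smooth Kolmogorov operators in four variables.
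\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a classical question about the infinitesimal description of Markov processes: which operators generate diffusions? Let us first fix the terminology. A \emph{Feller diffusion} on a locally compact space $E$ is a conservative Markov process with continuous paths whose transition semigroup $(P_t)_{t\ge0}$ is a $C_0$-semigroup on $C_\infty(E)$, the space of continuous functions vanishing at infinity. It is determined by its generator $(L,D(L))$. The model case, which goes back to Kolmogorov \cite{kolmogorov}, is $E=\R^d$ and
\begin{equation}\label{eq:1.1}
Lu=\frac12\sum_{i,j=1}^d a_{ij}\,\partial_i\partial_ju+\sum_{i=1}^d b_i\,\partial_iu,\qquad u\in C_c^\infty(\R^d).
\end{equation}
Not every Feller diffusion is of this form, as one sees by applying an irregular homeomorphism or a singular time change to Brownian motion. For $d=1$, Feller \cite{feller} showed that these two operations account for all regular diffusions: $L=\frac{d}{dm}\frac{d}{ds}$ with a scale function $s$ and a speed measure $m$, see also \cite{itomckean}. A counterpart in higher dimensions has been sought since then, see, e.g., \cite{dynkin} and the introduction of \cite{satoueno}.

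Several partial answers are known. If one assumes $C_c^\infty(\R^d)\subset D(L)$, then \eqref{eq:1.1} follows from Courr\`ege's theorem \cite{courrege}, but this assumption excludes the examples just mentioned. Dynkin's characteristic operator \cite{dynkin} needs no such assumption, but it is defined through the process and does not say which operators occur. Skorokhod \cite{skorokhod} proved that, after a time change, $L$ acts as a second order operator on smooth functions of elements of $D(L)$. This uses infinitely many coordinates, and it leaves open whether finitely many coordinates and their coefficients can determine the process.

On state spaces which are not locally compact, Goldys, Nendel and R\"ockner \cite{gnr} obtained an infinitesimal description by working on $C_b(E)$ with the mixed topology $\tau_1^{\mathscr M}$. For large classes of SDEs and SPDEs they also proved that the Kolmogorov operator determines the generator. Their starting point in these examples is the equation. Here we start from an arbitrary diffusion, and ask how far its generator can be from \eqref{eq:1.1}.

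Our first main result, Theorem \ref{thm:closure}, characterizes the generators of Feller diffusions on $\R^d$ for $d\ge3$. Among the generators of conservative Feller semigroups, they are exactly the graph limits in $C_\infty(\R^d)$ of operators
\begin{equation}\label{eq:1.2}
a(x)\big(\Delta+b(x)\cdot\nabla\big),\qquad a,b\text{ smooth and bounded},\quad \inf a>0.
\end{equation}
No symmetry, non-degeneracy or regularity is assumed for the limit.

Our second main result shows how large this closure is. Let $X$ be a diffusion on a Polish space $E$ whose law depends continuously on the starting point. By Theorem \ref{thm:three} there are a Feller diffusion $Z$ on $\R^3$, a closed invariant set $K$ and a continuous map $\pi\colon K\to E$ such that
\begin{equation}\label{eq:1.3}
\pi(Z_t)=X_{A_t},\qquad t\ge0,
\end{equation}
for all starting points in $K$. Here $A$ is an additive functional of $Z$ which is as close to $A_t=t$ as we wish. The set $\pi(K)$ contains any prescribed $\sigma$-compact set, so that $\pi$ can be taken onto if $E$ is locally compact. The dimension three is optimal (Proposition \ref{prop:plane}). On $\R^4$ one can achieve $A_t=t$, and then $Z$ and $X$ generate the same filtration (Theorem \ref{thm:four}). For instance, the solution of the stochastic 2D Navier--Stokes equations is a continuous function of a classical Feller diffusion on $\R^4$.

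It follows that the limit in Theorem \ref{thm:closure} cannot be replaced by a change of coordinates and time. Indeed, a Feller diffusion on $\R^3$ can carry infinitely many orthogonal martingales with the same quadratic variation, and then no well-posed It\^o equation in finitely many variables describes it (Corollary \ref{cor:ito}). On the other hand, the infinite dimensional diffusion semigroups of \cite[Section 4.1]{gnr} are recovered from operators \eqref{eq:1.2} in four variables (Corollary \ref{cor:mixed}).

Let us comment on related work. The closest predecessor of Theorem \ref{thm:closure} is due to Camar-Eddine and Seppecher \cite{ces}, who identified the Mosco closure of the forms $\int\alpha|\nabla u|^2dx$ for $d\ge3$. That result concerns symmetric operators on $L^2$, and the closure contains nonlocal forms. We share with it the idea of joining distant points by thin disjoint tubes. Our setting requires non-reversible transitions and estimates which hold at every starting point. Approximation theorems for Feller processes such as \cite{bs} assume that $C_c^\infty(\R^d)$ is a core.

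Theorems \ref{thm:three} and \ref{thm:four} may be compared with the classical fact that every compact metric dynamical system in discrete time is a factor of one on the Cantor set (see, e.g., \cite{darji}). The known reductions of Markov processes to locally compact state spaces, such as \cite{ray} and \cite{cmr}, give no bound on the dimension. For symmetric diffusions, heat kernel estimates imply upper bounds for the martingale dimension, see \cite{chenmurugan}, \cite{ebm} and the references therein. Corollary \ref{cor:ito} shows that the Feller property on $\R^3$ implies no such bound. Among our tools, projective limits of Markov processes appear in \cite{barlowevans}, and excessive functions with compact level sets in \cite{br}.

Two questions remain open. We do not know whether Theorem \ref{thm:closure} holds for $d=2$, nor whether the time change in \eqref{eq:1.3} can be removed on $\R^3$.

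The paper is organized as follows. Section \ref{sec:setup} contains the setup and the known results that we use. Section \ref{sec:closure} is devoted to the approximation by Kolmogorov operators. In Section \ref{sec:ext} we prove two extension results. They are used in Sections \ref{sec:three} and \ref{sec:four}, which treat universality in dimensions three and four. Section \ref{sec:appl} contains the applications, and Appendix \ref{app} a lemma on planar semimartingales.

\section{Basic definitions and setup}\label{sec:setup}

For a Polish space $E$ let $\Omega_E:=C([0,\infty);E)$, with the topology of locally uniform convergence. A \emph{diffusion} $X$ on $E$ is a measurable family $(\P_x)_{x\in E}$ of probability measures on $\Omega_E$, with $\P_x[X_0=x]=1$, under which the canonical process has the time-homogeneous Markov property. We write $P_t\vp(x):=\E_x[\vp(X_t)]$. A Borel set is \emph{invariant} if the process started at any of its points a.s.\ never leaves it. Filtrations are augmented in the usual way, and locally compact spaces are separable and metrizable.

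\begin{hypothesis}\label{hyp}
The map $x\mapsto\P_x$ is continuous for the weak topology of probability measures on $\Omega_E$.
\end{hypothesis}

\begin{definition}\label{def}
A diffusion satisfying Hypothesis \ref{hyp} is called a \emph{$C_b$-diffusion}. A \emph{smooth Kolmogorov operator} on $\R^d$ is an operator $a(\Delta+b\cdot\nabla)$ with $a\in C_b^\infty(\R^d)$, $\inf a>0$, and $b\in C_b^\infty(\R^d;\R^d)$.
\end{definition}

The closure of a smooth Kolmogorov operator, defined on $C_c^\infty(\R^d)$, generates a Feller diffusion \cite[Section 8.1]{ek}. We denote it by the same symbol. We shall use the Trotter--Kato theorem in the following form, see \cite[Theorem 1.6.1]{ek} and \cite[Theorem 19.25]{kallenberg}.

\begin{proposition}\label{prop:tk}
Let $L_n$, $L$ generate conservative Feller semigroups on a locally compact space $E$. The following are equivalent, all limits being taken in $C_\infty(E)$:
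\begin{enumerate}
\item[(i)] $(1-L_n)^{-1}f\to(1-L)^{-1}f$ for all $f\in C_\infty(E)$.
\item[(ii)] For every $u\in D(L)$ there are $u_n\in D(L_n)$ with $u_n\to u$ and $L_nu_n\to Lu$.
\item[(iii)] $e^{tL_n}f\to e^{tL}f$ for all $f\in C_\infty(E)$, locally uniformly in $t$.
\end{enumerate}
In this case, if $x_n\to x$, the processes started at $x_n$ converge in law on the Skorokhod space to the limit process started at $x$.
\end{proposition}

\begin{remark}\label{rem:basic}\
\begin{enumerate}
\item[(a)] For a $C_b$-diffusion, $(t,x)\mapsto P_t\vp(x)$ is continuous for all $\vp\in C_b(E)$. Hence $X$ is strong Markov, and $(P_t)_{t\ge0}$ is a $C_0$-semigroup on $(C_b(E),\tau_1^{\mathscr M})$ by \cite[Section 3]{gnr}.
\item[(b)] By Proposition \ref{prop:tk} with $L_n=L$, every Feller diffusion is a $C_b$-diffusion. Conversely, a $C_b$-diffusion on a locally compact space is a Feller diffusion if $P_tC_\infty(E)\subset C_\infty(E)$ for all $t$.
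\item[(c)] Hypothesis \ref{hyp} holds for the solutions of an SDE or SPDE whenever they depend continuously on the initial value, locally uniformly in time and in probability.
\end{enumerate}
\end{remark}

We also need the following facts on the topological dimension of separable metric spaces, see \cite[Chapter 1]{engelking}.

\begin{proposition}\label{prop:dim}\
\begin{enumerate}
\item[(a)] A space of dimension at most one is homeomorphic to a subset of $[0,1]^3$.
\item[(b)] A countable union of closed subspaces of dimension at most $n$ has dimension at most $n$.
\item[(c)] A compact metric space has dimension at most one if, for every $\ve>0$, it admits a continuous map into a finite graph whose fibres have diameter at most $\ve$.
\end{enumerate}
\end{proposition}

\section{Feller generators as limits of Kolmogorov operators}\label{sec:closure}

\begin{theorem}\label{thm:closure}
Let $d\ge3$, and let $(P_t)_{t\ge0}$ be a conservative Feller semigroup on $\R^d$ with generator $(L,D(L))$. Then the following are equivalent:
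\begin{enumerate}
\item[(a)] The associated process has continuous paths.
\item[(b)] There are smooth Kolmogorov operators $L_n$ such that, for every $u\in D(L)$, there are $u_n\in C_c^\infty(\R^d)$ with $u_n\to u$ and $L_nu_n\to Lu$ uniformly on $\R^d$.
\item[(c)] There are smooth Kolmogorov operators $L_n$ such that $e^{tL_n}f\to P_tf$ uniformly on $[0,T]\times\R^d$ for all $T>0$ and $f\in C_\infty(\R^d)$.
\end{enumerate}
\end{theorem}

The idea is to replace the process by a Markov chain on a lattice, and to represent each lattice point by a bounded domain. A strong drift along the boundary makes this domain easy to enter and hard to leave, except through one small opening. The domains of the possible successors are placed around this opening.

\begin{proof}
The equivalence of (b) and (c) follows from Proposition \ref{prop:tk}. So does (c)$\Rightarrow$(a), because the continuous paths form a closed subset of the Skorokhod space.

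Assume (a). Let $\mathscr U\subset D(L)$ be a finite set with $\|u\|_\infty,\|Lu\|_\infty\le1$ for $u\in\mathscr U$, and let $\theta>0$ be small. Below, the constants in $O(\cdot)$ depend only on $d$. Since $C_\infty(\R^d)$ is separable and resolvents are contractions, by Proposition \ref{prop:tk} it suffices to find a smooth Kolmogorov operator $L_\theta$ such that
\begin{equation}\label{eq:goal}
\big\|(1-L_\theta)^{-1}(u-Lu)-u\big\|_\infty=O(\theta)\quad\text{for all }u\in\mathscr U.
\end{equation}

\medskip\noindent\emph{Step 1: a Markov chain.}
Choose $\ve\in(0,\theta]$ such that $u$ and $Lu$ oscillate by at most $\theta$ on balls of radius $4\ve$, and a closed ball $B_0$ outside of which $|Lu|\le\theta$, for all $u\in\mathscr U$. Let $\sigma:=\ve\wedge\inf\{t:|X_t-X_0|\ge\ve\}$. The laws $\P_x$, $x\in B_0$, are tight on $\Omega_{\R^d}$, so $h_*:=\inf_{x\in B_0}\E_x[\sigma]>0$. Put $\eta:=\theta h_*$. Choose $\delta\in(0,\theta\ve]$ such that all $u\in\mathscr U$ oscillate by at most $\eta$ on balls of radius $2\sqrt d\,\delta$, and let $V:=\delta\mathbb Z^d$.

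For $v\in V\cap B_0$ let $h_v:=\E_v[\sigma]$, and let $p(v,\cdot)$ be the $\P_v$-law of a measurably chosen point of $V\setminus\{v\}$ within distance $2\sqrt d\,\delta$ of $X_\sigma$. For $v\in V\setminus B_0$ let $h_v:=\ve$ and $p(v,v+\delta e_1):=1$. Then $h_*\le h_v\le\ve$ and $p(v,v)=0$. By path continuity, $p(v,w)=0$ if $|w-v|>2\ve$. Moreover,
\begin{equation}\label{eq:chain}
\Big|\sum_wp(v,w)u(w)-u(v)-h_vLu(v)\Big|\le2\theta h_v,\qquad v\in V,\ u\in\mathscr U.
\end{equation}
For $v\in B_0$ this follows from Dynkin's formula, and otherwise from the choice of $B_0$ and $\delta$.

\medskip\noindent\emph{Step 2: the domains.}
Let $R:=\delta/10$ and consider the half-balls and hemispheres
\[
D_v:=\{x\in B(v,R):x_1>v_1\},\qquad \Sigma_v:=\{x\in\partial B(v,R):x_1>v_1\}.
\]
For a Borel set $F\subset\Sigma_v$ let $\alpha_F(x)$ be its harmonic measure in $D_v$, and put $\alpha:=\alpha_{\Sigma_v}$. By odd reflection and Poisson's formula,
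\[
\nu_v(F):=\partial_1\alpha_F(v)/\partial_1\alpha(v)
\]
is the probability measure on $\Sigma_v$ with surface density proportional to $x_1-v_1$. By Vitali's covering theorem, finitely many disjoint small closed spherical caps cover $\Sigma_v$ up to an arbitrarily small measure. We distribute these caps among sets $\Sigma_{vw}$, $w\in V$, in such a way that $\Sigma_{vw}=\emptyset$ if $p(v,w)=0$ and
\begin{equation}\label{eq:caps}
\sum_w|\nu_v(\Sigma_{vw})-p(v,w)|\le\eta .
\end{equation}
For $v\notin B_0$ we use translates of one configuration.

Next we choose bounded connected open sets $S_w$, $w\in V$, with smooth boundaries and pairwise disjoint closures, such that for all $v,w\in V$
\begin{enumerate}
\item[(S1)] $S_w\cap B(w,2R)=\{x\in B(w,2R):x_1<w_1\}$ and $S_w\subset B(w,3\ve)$,
\item[(S2)] $S_w\cap D_v=\emptyset$ and $\Sigma_{vw}\subset\partial S_w$,
\item[(S3)] all but finitely many of the sets $S_w-w$ coincide.
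\end{enumerate}
To do so, enlarge the lower half of $B(w,2R)$ to a smooth body in the lower half of $B(w,3R)$. On each cap of $\Sigma_{vw}$ place a thin smooth lens outside $B(v,R)$. Join each such lens to the body at $w$ by a thin tube around an arc which otherwise avoids $\overline{B(w,2R)}$ and all bodies, lenses and half-balls. Since $d\ge3$, the arcs can be taken pairwise disjoint. To obtain (S3), first choose the tubes with $v\notin B_0$ periodically, and then the finitely many others. This is the only place where $d\ge3$ is used.

\medskip\noindent\emph{Step 3: the drift.}
Let $s_w$ be the signed distance to $\partial S_w$, negative in $S_w$. Let $\rho\in(0,R/32)$, to be fixed in Claim \ref{claim1}. By (S3) there are $\gamma\in(0,\rho/10]$ and $c_1>0$ with the following properties. The sets $\{s_w\le3\gamma\}$ are pairwise disjoint, the sets $\{s_w<-\gamma\}$ are connected, and $s_w$ is smooth with $|\Delta s_w|\le c_1$ on $\{|s_w|\le3\gamma\}$.

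Let $\chi\in C^\infty(\R)$ be positive on $(-\gamma,0)$ and zero elsewhere. Let $\psi\colon\R^d\to[0,1]$ be smooth, with $\psi=0$ on $B(0,\rho)$ and $\psi=1$ outside $B(0,2\rho)$. For $\lambda>0$ define
\[
b(x):=-\lambda\sum_{w\in V}\chi(s_w(x))\,\psi(x-w)\,\nabla s_w(x).
\]
In the rest of the proof, $\P_x$ and $\E_x$ refer to the diffusion $\xi$ with generator $\Delta+b\cdot\nabla$. Let $T_v$ be its exit time from
\[
G_v:=\{s_v<\gamma\}\cup D_v\subset B(v,4\ve).
\]
On $G_v$ only the term $w=v$ of $b$ is present, $b=0$ on $D_v$, and $\Sigma_{vw}\subset\partial G_v$.

Finally, fix a smooth function $\phi\ge0$, $\phi\ne0$, supported in $B(e_1/2,1/4)$, and put $\phi_v(x):=R^{-2}\phi((x-v)/R)$. Let $\mathscr G\phi_v$ be the solution of $-\Delta\mathscr G\phi_v=\phi_v$ in $D_v$ with zero boundary values. By Hopf's lemma and scaling we can normalize $\phi$, depending only on $d$, so that $\partial_1\mathscr G\phi_v(v)=\partial_1\alpha(v)$. Note that $\phi_w=0$ on $G_v$ for $w\ne v$.

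\begin{claim}\label{claim1}
One can choose $\rho$, and then $\lambda$, such that the following holds. For every $v\in V$, every bounded Borel function $g$ on $\partial G_v$ and every $h\in\R$, the function
\[
H(x):=\E_x\Big[g(\xi_{T_v})+h\int_0^{T_v}\phi_v(\xi_t)\,dt\Big],\qquad x\in\overline{G_v},
\]
satisfies
\[
\Big|H(x)-\int H\,d\nu_v-h\Big|\le\eta\,\|H\|_\infty\quad\text{for all }x\in\overline{S_v}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
By (S3) it suffices to consider one $v$. We write $s=s_v$ and $\ell:=\int H\,d\nu_v+h$, and we may assume $\|H\|_\infty=1$. By the strong Markov property at the exit time from $D_v$, we have $H=H_0+H_1$ in $D_v$. Here $H_0$ is the integral of $H$ over the flat face with respect to harmonic measure, and $H_1$ is the corresponding integral over $\Sigma_v$ plus $h\mathscr G\phi_v$.

The functions $H_1$ and $\alpha$ are bounded by $2$, harmonic in $D_v\cap B(v,R/4)$, and zero on the flat face. Furthermore, $R\,\partial_1\alpha(v)$ is a positive constant and $\partial_1H_1(v)=\ell\,\partial_1\alpha(v)$. Odd reflection and interior derivative estimates give $H_1/\alpha=\ell+O(\rho/R)$ on $D_v\cap\overline{B(v,4\rho)}$. We fix $\rho$ so that this error is at most $\eta/2$.

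Suppose that $M:=\sup_{\overline{S_v}}H>\ell+\eta$. The flat face is contained in $\overline{S_v}$, hence
\begin{equation}\label{eq:gain}
H\le(1-\alpha)M+\alpha(\ell+\eta/2)\le M-\alpha\eta/2\quad\text{on }D_v\cap\overline{B(v,4\rho)}.
\end{equation}
Define
\[
Q:=\overline{S_v}\cup\overline{B(v,4\rho)},\quad
J:=\overline{B(v+\rho e_1/2,\rho/4)},\quad
\Lambda:=\{s\le-\gamma/2\}\cup\big(\overline{B(v,2\rho)}\cap\{s\le\gamma\}\big).
\]
By \eqref{eq:gain}, $H\le M$ on $Q$ and $H\le M-c_2\eta$ on $J$, where $c_2:=\frac12\inf_J\alpha>0$. We shall prove:
\begin{enumerate}
\item[(i)] From any point of $\overline{S_v}$, the process $\xi$ reaches $\{s=\gamma\}$ before $\Lambda$ with probability at most $\ve_\lambda$, where $\ve_\lambda\to0$ as $\lambda\to\infty$.
\item[(ii)] From any point of $\Lambda$, it reaches $J$ before leaving $Q$ with probability at least $c_3>0$, where $c_3$ does not depend on $\lambda$.
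\end{enumerate}
Since $\phi_v=0$ on $Q\cup\{s\le\gamma\}$, the strong Markov property then yields
\[
M\le\sup_\Lambda H+2\ve_\lambda\le M-c_2c_3\eta+2\ve_\lambda .
\]
This is a contradiction once $2\ve_\lambda<c_2c_3\eta$. Applying the same argument to $-H$ gives the Claim.

To prove (i), let
\[
k(r):=\int_{-\gamma/2}^r\exp\Big(\int_0^{r'}(\lambda\chi(r'')-c_1)\,dr''\Big)dr'.
\]
On $\{s<\gamma\}\setminus\Lambda$ we have $\psi(\cdot-v)=1$, so that $(\Delta+b\cdot\nabla)k(s)=k'(s)(\Delta s-c_1)\le0$. Hence (i) holds with $\ve_\lambda:=k(0)/k(\gamma)$. Indeed, $k(0)\to0$ by dominated convergence, whereas $k(\gamma)-k(0)>0$ does not depend on $\lambda$.

To prove (ii), we first show that $\xi$ reaches $\{s\le-2\gamma\}$ before leaving $Q$ with a probability bounded below independently of $\lambda$. On $\{-2\gamma<s<0\}$ we have $(\Delta+b\cdot\nabla)e^{-c_1s}\ge0$. So, from a point with $s\le-\gamma/2$, this probability is at least $(e^{c_1\gamma/2}-1)/(e^{2c_1\gamma}-1)$. The remaining points of $\Lambda$ lie in $\overline{B(v,2\rho)}\cap\{|s|\le\gamma\}$. In $B(v,4\rho)$ we have $s=x_1-v_1$, and $b$ is a nonnegative multiple of $-e_1$. Let $B$ be the Brownian motion driving $\xi$. On the event
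\[
\sup_{t\le1}|\sqrt2B_t+4\gamma te_1|<\gamma,
\]
the process therefore reaches $\{s=-2\gamma\}$ by time $1$, before leaving $B(v,4\rho)$. This event has a positive probability which does not depend on $\lambda$.

Finally, $\{s<-\gamma\}\cup B(v,\rho)$ is a connected open subset of $Q$ on which $b=0$. It contains $J$ and the compact set $\{s\le-2\gamma\}$. From the latter set, Brownian motion hits $J$ before leaving this open set with a probability bounded below. This proves (ii).
\end{proof}

\begin{claim}\label{claim2}
The function $H(x):=\E_x\int_0^{T_v}\phi_v(\xi_t)\,dt$ satisfies $H=O(1)$ on $\overline{G_v}$ and $H=1+O(\eta)$ on $\overline{S_v}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
The function $H$ is bounded, and by the strong Markov property $\|H\|_\infty$ is its supremum over the support of $\phi_v$. From there, $\xi$ leaves $D_v$ through $\Sigma_v\cap\{x_1-v_1\ge R/2\}$ with probability at least $c=c(d)>0$. This set is disjoint from $G_v$ by (S1). Hence $\|H\|_\infty\le\|\mathscr G\phi_v\|_\infty+(1-c)\|H\|_\infty$, and $\|H\|_\infty=O(1)$. Since $H=0$ on the caps, \eqref{eq:caps} gives $\int H\,d\nu_v=O(\eta)$. Now apply Claim \ref{claim1}.
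\end{proof}

\noindent\emph{Step 4: the speed, and \eqref{eq:goal} on the domains.}
By (S3) there is $m_0>0$ with $m_0\delta^2\le\theta$ and $m_0\E_x[T_v]\le\eta$ for all $v$ and $x$. Put
\[
m:=m_0+\sum_{v\in V}h_v\phi_v,\qquad L_\theta:=\frac1m\,(\Delta+b\cdot\nabla).
\]
This is a smooth Kolmogorov operator. Its diffusion $\zeta$ is the time change of $\xi$ by the inverse of $\int_0^tm(\xi_r)\,dr$. It leaves $G_v$ at the point $\xi_{T_v}$ and at the time $\tau:=\int_0^{T_v}m(\xi_t)\,dt$. By Claim \ref{claim2}, $\E_x[\tau]=h_v(1+O(\theta))$ on $\overline{S_v}$ and
\[
\E_x[\tau^2]\le2\big(\sup_y\E_y[\tau]\big)^2=O(h_v^2)=O(\theta h_v).
\]
Therefore
\begin{equation}\label{eq:q}
q(x):=\E_x[1-e^{-\tau}]=h_v(1+O(\theta)),\qquad x\in\overline{S_v}.
\end{equation}

Fix $u\in\mathscr U$, and put $f:=u-Lu$ and $\tilde u:=(1-L_\theta)^{-1}f$, so that $|\tilde u|\le2$. Let
\[
\kappa:=\sup_{v\in V}\,\sup_{x\in\overline{S_v}}|\tilde u(x)-u(v)|.
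\]
Fix $v$ and $x\in\overline{S_v}$. Define $g:=u(w)$ on $\Sigma_{vw}$, $w\in V$, and $g:=u(v)$ on the rest of $\partial G_v$. By Claim \ref{claim1} and \eqref{eq:caps},
\[
\E_x[g(\xi_{T_v})]=\sum_wp(v,w)u(w)+O(\eta),\qquad
\P_x\Big[\xi_{T_v}\notin\bigcup_w\Sigma_{vw}\Big]=O(\eta).
\]
By (S2), $|\tilde u-g|\le\kappa$ on the caps. Moreover, $g=u(v)+O(\theta)$, and $f=f(v)+O(\theta)$ on $G_v$. We insert this into
\[
\tilde u(x)=\E_x\Big[\int_0^\tau e^{-t}f(\zeta_t)\,dt+e^{-\tau}\tilde u(\xi_{T_v})\Big].
\]
Up to an error of at most $(1-q(x))\kappa+O(\theta h_v)$, the right hand side equals
\[
q(x)f(v)+\sum_wp(v,w)u(w)-q(x)u(v)=\sum_wp(v,w)u(w)-q(x)Lu(v).
\]
By \eqref{eq:chain} and \eqref{eq:q}, this is $u(v)+O(\theta h_v)$. Hence, with a constant $C=C(d)$,
\[
|\tilde u(x)-u(v)|\le\kappa-q(x)(\kappa-C\theta).
\]
Since $q\ge h_*/2$, taking the supremum shows that $\kappa\le C\theta$. Thus $\tilde u=u+O(\theta)$ on $S:=\bigcup_v\overline{S_v}$.

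\medskip\noindent\emph{Step 5: the remaining starting points.}
Let $x\notin S$ and let $T$ be the hitting time of $S$. Up to time $T$, the process $\xi$ is a Brownian motion with generator $\Delta$. By (S1), every ball of radius $\sqrt d\,\delta$ contains a ball of radius $R$ lying in $S$. So, in each time interval of length $\delta^2$, the set $S$ is hit with a conditional probability bounded below in terms of $d$. It follows that $\E_x[T]=O(\delta^2)$ and
\[
\P_x[|\xi_T-x|>\ve]=O(\delta^2/\ve^2)=O(\theta).
\]
Since $m\le m_0+O(\ve\delta^{-2})$, the process $\zeta$ reaches $S$ in mean time $O(\theta)$. Consequently,
\[
\tilde u(x)=\E_x[\tilde u(\xi_T)]+O(\theta)=\E_x[u(\xi_T)]+O(\theta)=u(x)+O(\theta).
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{remark}
The operator $L_\theta$ is built from local data only, namely from the laws of $X_\sigma$ and the means of $\sigma$ at finitely many starting points. Here $\sigma\le\ve$ and $|X_\sigma-X_0|\le\ve$.
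\end{remark}

\section{Two extension results}\label{sec:ext}

We first show that one additional increasing coordinate turns a $C_b$-diffusion into a Feller diffusion on a locally compact space.

\begin{proposition}\label{prop:lc}
Let $Y$ be a $C_b$-diffusion on a Polish space $G$, and let $\mathscr M\neq\emptyset$ be a countable union of weakly compact sets of probability measures on $G$. Then there is a function $W\colon G\to[0,\infty]$ with compact sublevel sets, finite $\mu$-a.e.\ for every $\mu\in\mathscr M$, such that
\[
(Y_t,U_t),\qquad U_t:=u\vee\sup_{s\le t}W(Y_s),
\]
is a Feller diffusion on the locally compact space $\widetilde G:=\{(y,u)\in G\times[0,\infty):W(y)\le u\}$.
\end{proposition}

\begin{proof}
Fix a complete metric on $G$, and write $\mathscr M=\bigcup_n\mathscr M_n$ with increasing compact sets $\mathscr M_n$. By Hypothesis \ref{hyp} and Prohorov's theorem, $\{\P_\mu:\mu\in\mathscr M_n\}$ is tight on $\Omega_G$. Hence there is a compact set $C_n\subset G$ so large that the functions
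\[
g_n:=e^{n^2}\big(1\wedge n\dist(\cdot,C_n)\big),\qquad v_n(y):=\E_y\Big[\sup_{t\ge0}e^{-t}g_n(Y_t)\Big]
\]
satisfy $\int v_n\,d\mu\le2^{-n}$ for all $\mu\in\mathscr M_n$. Each $v_n$ is bounded and continuous, $v_n\ge g_n$, and $e^{-t}P_tv_n\le v_n$. Define
\[
w_n:=\frac1n\log(1+v_n),\qquad W:=\sup_nw_n .
\]
Since $W\le\sum_nv_n$, we have $\int W\,d\mu<\infty$ for $\mu\in\mathscr M$. If $W(y)\le u\le n$, then $g_n(y)\le v_n(y)<e^{n^2}$, so $\dist(y,C_n)<1/n$. Thus $\{W\le u\}$ is closed and totally bounded, hence compact. It follows that the sets $\widetilde G\cap\{u\le c\}$ are compact, and $\widetilde G$ is locally compact.

The maximal inequality for the positive supermartingale $e^{-t}(1+v_n(Y_t))$ gives
\[
\P_y\Big[\sup_{t\le T}w_n(Y_t)>w_n(y)+\ve\Big]\le e^{T-n\ve},\qquad T,\ve>0.
\]
Let $U^N$ be defined like $U$, with $\max_{n\le N}w_n$ in place of $W$. On $\widetilde G$ we have $w_n(y)\le u$ for all $n$. Therefore
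\begin{equation}\label{eq:UN}
\sup_{(y,u)\in\widetilde G}\P_y\Big[\sup_{t\le T}(U_t-U_t^N)>\ve\Big]\le\sum_{n>N}e^{T-n\ve}\longrightarrow0\quad\text{as }N\to\infty.
\end{equation}
The path $U^N$ is continuous and is a continuous function of $(Y,u)\in\Omega_G\times[0,\infty)$. By \eqref{eq:UN}, $U$ is a.s.\ finite and continuous, and the law of $(Y,U)$ depends continuously on $(y,u)\in\widetilde G$. Clearly, $(Y,U)$ stays in $\widetilde G$ and is Markov. As $U$ is nondecreasing, the semigroup preserves $C_\infty(\widetilde G)$, and Remark \ref{rem:basic}(b) applies.
\end{proof}

The second result allows us to work on closed subsets of $\R^d$.

\begin{proposition}\label{prop:ext}
Every Feller diffusion on a nonempty closed set $K\subset\R^d$ is the restriction of a Feller diffusion on $\R^d$ for which $K$ is invariant.
\end{proposition}

\begin{proof}
Let $r:=\dist(\cdot,K)$. On $\R^d\setminus K$ we have $|\nabla r|=1$ a.e., and $\Delta r\le(d-1)/r$ and $\Delta r^2\le2d$ in the sense of distributions. Let $\beta$ be a Borel version of $-\frac{d+1}{2r}\nabla r$ with $|\beta|\le\frac{d+1}{2r}$. Then
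\[
\big(\tfrac12\Delta+\beta\cdot\nabla\big)r\le-\frac1r,\qquad\big(\tfrac12\Delta+\beta\cdot\nabla\big)r^2\le-1 .
\]
For $x\notin K$, Girsanov's theorem gives a solution of $dZ=\beta(Z)\,dt+dB$, $Z_0=x$, unique in law, up to the time $\tau:=\lim_k\inf\{t:r(Z_t)\le1/k\}$. It spends no time in Lebesgue null sets. It\^o's formula for mollifications of $r$ and $r^2$, together with localization, yields
\[
\E_x\int_0^\tau\frac{dt}{r(Z_t)}\le r(x),\qquad\E_x[\tau]\le r(x)^2 .
\]
Hence $Z_\tau:=\lim_{t\uparrow\tau}Z_t$ exists and lies in $K$, and with $C=C(d)$,
\begin{equation}\label{eq:hit}
\E_x[\tau]\le r(x)^2,\qquad\E_x\Big[\sup_{t\le\tau}|Z_t-x|\Big]\le Cr(x).
\end{equation}
After time $\tau$ we continue with the given diffusion on $K$. This defines a diffusion on $\R^d$. Let $(Q_t)$ be its semigroup, $f\in C_\infty(\R^d)$ and $t>0$.

By \eqref{eq:hit} and the joint continuity of the semigroup on $K$, the function $Q_tf$ is continuous at the points of $K$. Near a point outside $K$, and until it leaves a small ball, $Z$ agrees with a Brownian motion with bounded Borel drift. The semigroup $(Q_h')$ of the latter is strong Feller. On a smaller ball, $Q_tf=Q_hQ_{t-h}f$ is the uniform limit of the continuous functions $Q_h'Q_{t-h}f$ as $h\to0$. So $Q_tf$ is continuous.

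Finally, $\beta$ is bounded on $\{r\ge1\}$. Together with \eqref{eq:hit}, this shows that $\sup_{s\le t\wedge\tau}|Z_s-x|$ is tight uniformly in $x$. Since $\sup_{s\le t}|Q_sf|$ vanishes at infinity on $K$, we obtain $Q_tf\in C_\infty(\R^d)$. Path continuity gives $Q_tf\to f$ pointwise as $t\to0$, which implies strong continuity.
\end{proof}

\section{Universality in dimension three}\label{sec:three}

We call a function $A\colon[0,\infty)\to[0,\infty)$ a \emph{clock} if $A_0=0$ and both $A_t$ and $t-A_t$ are nondecreasing. Thus $t-A_t$ is the delay accumulated up to time $t$.

\begin{theorem}\label{thm:three}
Let $(\P_x)_{x\in E}$ be a $C_b$-diffusion on a Polish space $E$, let $C\subset E$ be nonempty and $\sigma$-compact, and let $\eta>0$. Then there exist
\begin{itemize}
\item a Feller diffusion $Z$ on $\R^3$, with laws $(\Q_z)$,
\item a closed invariant set $K\subset\R^3$ of topological dimension at most one,
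\item a continuous map $\pi\colon K\to E$ with $C\subset\pi(K)$,
\item a continuous additive functional $A$ of $Z$ on $K$,
\end{itemize}
such that the following holds under $\Q_z$ for every $z\in K$:
\begin{enumerate}
\item[(a)] $A$ is a clock, $A_t\to\infty$ a.s., and $\E[t-A_t]\le\eta(1+t)$ for all $t\ge0$.
\item[(b)] $\pi(Z_t)=X_{A_t}$ for all $t\ge0$, where $X$ has the law $\P_{\pi(z)}$.
\end{enumerate}
\end{theorem}

The proof iterates the following lemma. It adds to a diffusion a coordinate which moves on a graph and which determines the state of the diffusion up to a small error.

\begin{lemma}\label{lem:step}
Let $Y$ be a Feller diffusion on a compact metric space $(S,\varrho)$, and let $\ve,\eta>0$. Then there are a finite graph $\Gamma$, a closed set $S'\subset S\times\Gamma$ projecting onto $S$, and a Feller diffusion $Y'$ on $S'$, such that:
\begin{enumerate}
\item[(i)] If $(y,g),(\tilde y,g)\in S'$, then $\varrho(y,\tilde y)\le4\ve$.
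\item[(ii)] For every starting point $(y,g)\in S'$, the first component of $Y'$ can be written as $(Y_{A_t})_{t\ge0}$. Here $Y$ is started at $y$, and $A$ is a random clock with $A_t\to\infty$ and $\E[t-A_t]\le\eta(1+t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite set $V\subset S$ and a continuous partition of unity $(p_v)_{v\in V}$ with $p_v(y)=0$ if $\varrho(y,v)\ge\ve$. The graph $\Gamma$ has vertices $a_v,c_v$ for $v\in V$, and edges of unit length of two kinds. For each $v$ there is an edge $e_v$ from $a_v$ to $c_v$, which we identify with $[0,1]$. For each pair $(v,w)$ there is an edge $e_{vw}$ from $c_v$ to $a_w$. Let $\Gamma_v:=\bigcup_we_{vw}$ be the star with centre $c_v$. Define $S'$ as the union of the closed sets
\begin{align*}
&\{(y,\theta)\in S\times e_v:\ \varrho(y,v)\le(1+\theta)\ve\},&&v\in V,\\
&\{(y,g)\in S\times e_{vw}:\ \varrho(y,v)\le2\ve,\ \varrho(y,w)\le\ve\},&&v,w\in V.
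\end{align*}
Then $S'$ projects onto $S$, and (i) holds. The process $Y'$ alternates between two kinds of phases.

\emph{Running.} From $(y,\theta)\in S'\cap(S\times e_v)$, the first component moves as $Y$ and the second one as
\[
\theta_t:=t+\max\Big\{\theta,\ \sup_{s\le t}\big(\ve^{-1}\varrho(Y_s,v)-1-s\big)\Big\},
\]
until $\theta_t=1$, i.e., until $c_v$ is reached. The pair is Markov and stays in $S'$. Since $\theta_t-t$ is nondecreasing, the duration and the stopped path are continuous functions of $(Y,\theta)$.

\emph{Waiting.} From $(y,g)\in S'\cap(S\times\Gamma_v)$, the first component stays at $y$. The second one moves as a Walsh Brownian motion \cite{bpy} on $\Gamma_v$ with weights $(p_w(y))_{w\in V}$, run at speed $\lambda$, until it reaches one of the ends $a_w$. From $c_v$ it enters only edges with $p_w(y)>0$, so the pair stays in $S'$. The mean duration is at most $1/\lambda$. The joint law of the duration and the stopped path is continuous in $(y,g)$. To see this, use one reflecting Brownian motion for the distance from $c_v$, and assign its excursions to edges by independent uniform random variables.

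Every run, except possibly the first, starts with $\theta=0$ and $\varrho(y,v)\le\ve$. By compactness there is $c\in(0,1/4]$ such that $Y$ stays within $\ve/2$ of its starting point up to time $c$ with probability at least $1/2$, for all starting points. On this event the run lasts longer than $c$. Hence the total length of the runs is a.s.\ infinite, and the expected number of phases begun by time $t$ is at most $C(1+t)$. The constant $C$ depends neither on $\lambda$ nor on the starting point.

Thus the concatenation of the phases is defined for all times. The current phase is determined by the current state, so $Y'$ is a diffusion on $S'$. If $A_t$ is the time spent running up to time $t$, then $\E[t-A_t]\le C(1+t)/\lambda$. This gives (ii) for large $\lambda$.

It remains to check Hypothesis \ref{hyp}. The space $S'$ is the union of the finitely many closed sets $S'\cap(S\times e_v)$ and $S'\cap(S\times\Gamma_v)$. On each of them, by induction on $k$, the law of the path up to the end of the $k$-th phase is continuous in the starting point. Here we allow the first phase to have duration zero. The probability that $k$ phases are completed by time $t$ tends to zero as $k\to\infty$, uniformly in the starting point. So the law of $Y'$ is continuous on each of these sets, hence on $S'$.
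\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
\emph{Step 1: a compact state space.} Apply Proposition \ref{prop:lc} to $X$ and $\mathscr M=\{\delta_x:x\in C\}$. We obtain a Feller diffusion $(X,U)$ on a locally compact space $\widetilde E$ whose projection to $E$ contains $C$. Add a trap $\partial$ at infinity, and a coordinate which rotates on $\mathbb T=\R/\mathbb Z$ with unit speed. This gives a Feller diffusion $Y^0$ on the compact space $S_0:=(\widetilde E\cup\{\partial\})\times\mathbb T$. Let $\varrho_0$ be a metric on $S_0$.

\emph{Step 2: the projective limit.} For $n\ge1$, apply Lemma \ref{lem:step} to $Y^{n-1}$ on $(S_{n-1},\varrho_{n-1})$ with the parameters $2^{-n}$ and $2^{-n}\eta$. We obtain $Y^n$ on $S_n\subset S_{n-1}\times\Gamma_n$. Let $\varrho_n$ be the sum of $\varrho_{n-1}$ and a metric on $\Gamma_n$ bounded by $2^{-n}$. Let
\[
S_\infty:=\{z=(z_n)_{n\ge0}:\ z_n\in S_n,\ z_n\text{ projects to }z_{n-1}\text{ for }n\ge1\},
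\]
with the metric $\lim_n\varrho_n$. This is a compact space which projects onto each $S_n$. By Lemma \ref{lem:step}(i), the fibres of the natural map $S_\infty\to\Gamma_n$ have diameter at most $5\cdot2^{-n}$. Hence $\dim S_\infty\le1$ by Proposition \ref{prop:dim}(c).

Fix $z\in S_\infty$. Gluing the couplings of Lemma \ref{lem:step}(ii), we realize on one probability space the processes $Y^n$, started at $z_n$, and clocks $A^n$ such that $Y^n$ projects to $Y^{n-1}\circ A^n$. The clocks $A^{k,n}:=A^{k+1}\circ\dots\circ A^n$ decrease in $n$, and
\[
t-A^{k,n}_t\le\sum_{j>k}(t-A_t^j).
\]
Their limits $A^{k,\infty}$ are clocks which satisfy
\begin{equation}\label{eq:clocks}
A^{k,\infty}=A^{k,n}\circ A^{n,\infty},\qquad\E[t-A^{n,\infty}_t]\le2^{-n}\eta(1+t).
\end{equation}
By the second relation, $A^{n,\infty}$ is bounded with probability at most $2^{-n}\eta$. Since $A^{0,n}_t\to\infty$ a.s.\ for every $n$, the first relation shows that $A:=A^{0,\infty}$ tends to infinity a.s. It also shows that
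\[
Z_t:=\big(Y^k\circ A^{k,\infty}(t)\big)_{k\ge0}
\]
is a continuous process in $S_\infty$. Let $\Q_z$ be its law and $Q_tf(z):=\E[f(Z_t)]$.

\emph{Step 3: the Feller and Markov properties.} For $n\ge k$, the $S_k$-component of $Y^n$ is $Y^k\circ A^{k,n}$, and
\[
0\le A^{k,n}_t-A^{k,\infty}_t\le t-A_t^{n,\infty}.
\]
The laws of $Y^k$ are tight uniformly in the starting point. So, by \eqref{eq:clocks}, the $S_k$-component of $Y^n$ converges to that of $Z$ as $n\to\infty$, locally uniformly in time and in probability, uniformly in $z$. Consequently, $z\mapsto\Q_z$ is continuous.

Let $(P^n_t)$ be the semigroup of $Y^n$, and let $f\in C(S_k)$, regarded as a function on $S_n$ for $k\le n\le\infty$. By the above, $P_t^nf(z_n)\to Q_tf(z)$ uniformly on $S_\infty$. Let $F$ be a bounded continuous function of the $S_k$-component of the path up to time $s$. We let $n\to\infty$ in
\[
\E[F(Y^n)f(Y^n_{s+t})]=\E[F(Y^n)P^n_tf(Y^n_s)].
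\]
On the right hand side we first replace $P^n_tf$ by $P_t^jf$ with a large fixed $j$. The error is uniformly small, because $S_\infty$ projects onto $S_n$. We obtain $\E[F(Z)f(Z_{s+t})]=\E[F(Z)Q_tf(Z_s)]$. Hence $Z$ is a Feller diffusion on $S_\infty$. Moreover, $A_t$ is the total increase of the $\mathbb T$-coordinate of $Z$ up to time $t$, so $A$ is a continuous additive functional.

\emph{Step 4: the embedding.} Let $K:=\{z\in S_\infty:z_0\in\widetilde E\times\mathbb T\}$, and let $\pi(z)$ be the $E$-component of $z_0$. Then $C\subset\pi(K)$, and (a) and (b) hold by construction. The set $K$ is open and not compact, and both $K$ and its complement are invariant. So $Z$ is a Feller diffusion on $K$. By Proposition \ref{prop:dim}(a) and (b), the one-point compactification of $K$ embeds into the sphere $\mathbb S^3$. Removing the image of the added point, we identify $K$ with a closed subset of $\R^3$. Proposition \ref{prop:ext} completes the proof.
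\end{proof}

By Proposition \ref{prop:ext}, the theorem also holds on $\R^d$ for every $d>3$. It fails for $d=2$, and hence for $d=1$.

\begin{proposition}\label{prop:plane}
Let $Z$ be a Feller diffusion on a nonempty closed set $K\subset\R^2$, and let $A$ be a nondecreasing continuous additive functional with $A_t\to\infty$. Then there is no Borel map $\pi\colon K\to\R^4$ such that, for every starting point, $\pi(Z_t)=B_{A_t}$, $t\ge0$, with a Brownian motion $B$ in $\R^4$.
\end{proposition}

\begin{proof}
Suppose that $\pi$ exists. By the strong Markov property at $\inf\{t:A_t>0\}$, there is a starting point $z$ from which a.s.\ $A_t>0$ for all $t>0$. Let $Z^1,Z^2,Z^3$ be independent copies started at $z$. Independent Brownian motions in $\R^4$ with a common starting point a.s.\ do not return to it and have no other common point \cite[Chapters 3 and 9]{mp}. Hence the sets $Z^i((0,\infty))$ are a.s.\ pairwise disjoint and do not contain $z$.

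Each $Z^i([0,1])$ contains a simple arc $\ell_i$ starting at $z$. These three arcs meet only at $z$, so they have a cyclic order around $z$. We claim that this order does not depend on the choice of the arcs. Fix $\ell_2$ and $\ell_3$. By the Schoenflies theorem we may assume that $\ell_2\cup\ell_3$ is a straight segment through $z$. For small $t$, the connected set $Z^1((0,t])$ lies in a small disc around $z$ and avoids the segment, so it lies in one half-disc. Since $Z^1([t,1])$ has positive distance from $z$, every choice of $\ell_1$ begins in this half-disc. So the order does not depend on $\ell_1$, and by symmetry the claim follows.

The arcs may be chosen in $Z^i([0,t])$ for any $t>0$. The event that the order is positive is therefore, for each $t>0$, a.s.\ equal to an analytic set of paths on $[0,t]$. By Blumenthal's law for the Feller process $(Z^1,Z^2,Z^3)$, it has probability $0$ or $1$. Exchanging $Z^1$ and $Z^2$ shows that its probability is $1/2$, a contradiction.
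\end{proof}

\section{Universality in dimension four without time change}\label{sec:four}

\begin{theorem}\label{thm:four}
Let $(\P_x)_{x\in E}$ be a $C_b$-diffusion on a Polish space $E$, and let $C\subset E$ be nonempty and $\sigma$-compact. Then there exist a Feller diffusion $Z$ on $\R^4$ with laws $(\Q_z)$, a closed invariant set $K\subset\R^4$, and a continuous map $\pi\colon K\to E$ with $C\subset\pi(K)$, such that for every $z\in K$:
\begin{enumerate}
\item[(a)] Under $\Q_z$, the process $\pi(Z)$ has the law $\P_{\pi(z)}$.
\item[(b)] Under $\Q_z$, the processes $Z$ and $\pi(Z)$ generate the same filtration.
\end{enumerate}
\end{theorem}

The first three coordinates of $Z$ will be functions of the present state $X_t$ and of a constant label. The fourth one is the increasing coordinate of Proposition \ref{prop:lc}.

\begin{proof}
\emph{Step 1: coordinates.} Consider the functions $u=\int_0^\infty e^{-kt}P_tf\,dt$, where $k\in\N$ and $f$ runs through a countable subset of $C_b(E)$ which separates points. Enumerate them as $u_1,u_2,\dots$. They are continuous, and they separate points because $ku\to f$ pointwise as $k\to\infty$. Each $u_j(X)$ is a continuous semimartingale under every $\P_x$, since $u(X_t)-\int_0^t(ku-f)(X_s)\,ds$ is a martingale.

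Let $\mathscr N\subset\R^\N$ be the set of sequences with at most one rational term, a version of N\"obeling's space. Its topology has a base of sets defined by finitely many strict inequalities with rational bounds. The boundary of such a set is contained in finitely many closed sets $\mathscr N\cap\{y_j=q\}$, $q\in\mathbb Q$. Each of these is homeomorphic to a countable power of the irrationals, hence zero-dimensional. By Proposition \ref{prop:dim}, $\dim\mathscr N\le1$, and $\mathscr N$ embeds into $[0,1]^3$.

Let $\Xi:=((0,1)\setminus\mathbb Q)^\N$, a Polish space, and let $\lambda$ be the product of Lebesgue measures on $\Xi$. Put
\[
G':=\{(x,\xi)\in E\times\Xi:\ u_j(x)-\xi_j\in\mathbb Q\text{ for at most one }j\}.
\]
The map $(x,\xi)\mapsto(u_1(x)-\xi_1,\xi_1,u_2(x)-\xi_2,\xi_2,\dots)$ is a continuous injection of $G'$ into $\mathscr N$. So there is a continuous injection $\Phi\colon G'\to[0,1]^3$.

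\emph{Step 2: an invariant Polish subset.} Define
\[
q(x,\xi):=\P_x\big[(X_t,\xi)\notin G'\text{ for some }t\ge0\big],\qquad G:=\{q=0\}\subset G'.
\]
The event in this definition is the union of the countably many events
\begin{equation}\label{eq:bad}
\big\{(u_i(X_t),u_j(X_t))=(\xi_i+r,\xi_j+r')\text{ for some }t\le T\big\},
\end{equation}
where $i\ne j$, $r,r'\in\mathbb Q$ and $T\in\N$. Each of them is given by a closed subset of $\Omega_E\times\Xi$. By Hypothesis \ref{hyp}, its probability is upper semicontinuous in $(x,\xi)$. Hence $G$ is a $G_\delta$-set, and thus Polish.

By Lemma \ref{lem:area}, the range of $(u_i(X),u_j(X))$ is a.s.\ a Lebesgue null set. By Fubini's theorem, for every $x\in E$, the events \eqref{eq:bad} are $\P_x$-null for $\lambda$-a.e.\ $\xi$. In other words,
\begin{equation}\label{eq:full}
(\delta_x\otimes\lambda)(G)=1\quad\text{for every }x\in E.
\end{equation}

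Furthermore, $G$ is invariant for $Y_t:=(X_t,\xi)$. Otherwise, for some $(x,\xi)\in G$, the optional section theorem would give a stopping time $\tau$ with $\P_x[\tau<\infty]>0$ and $q(X_\tau,\xi)>0$ on $\{\tau<\infty\}$. The strong Markov property would then imply $q(x,\xi)>0$.

For probability measures carried by a subspace of a metric space, weak convergence on the subspace and on the whole space are equivalent. Hence $Y$ is a $C_b$-diffusion on $G$, and $x\mapsto\delta_x\otimes\lambda$ is a continuous map into the probability measures on $G$.

\emph{Step 3: the embedding.} Apply Proposition \ref{prop:lc} to $Y$ and $\mathscr M:=\{\delta_x\otimes\lambda:x\in C\}$. By \eqref{eq:full}, the projection of $\widetilde G$ to $E$ contains $C$. The map
\[
\widetilde G\ni(y,u)\mapsto(\Phi(y),u)\in\R^4
\]
is continuous and injective. It is proper, because the sets $\widetilde G\cap\{u\le c\}$ are compact. So it is a homeomorphism onto a closed set $K\subset\R^4$, and
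\[
Z_t:=\Big(\Phi(X_t,\xi),\ u\vee\sup_{s\le t}W(X_s,\xi)\Big)
\]
is a Feller diffusion on $K$. Let $\pi$ be the inverse homeomorphism followed by the projection to $E$. Then $\pi(Z)=X$, and $Z$ is adapted to $X$ for each fixed starting point. This gives (a) and (b). Proposition \ref{prop:ext} extends $Z$ to $\R^4$.
\end{proof}

\begin{remark}\label{rem:necessary}
The restrictions in Theorem \ref{thm:four} are close to necessary. If its conclusion holds, then $\pi(K)$ is the union of the compact sets $\pi(K\cap\overline{B(0,n)})$, and $x\mapsto\P_x$ is continuous on each of them.
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Non-existence of It\^o coordinates}

A recurrent regular diffusion on $\R$ becomes a Brownian motion if one applies its scale function and changes time. On $\R^3$ there is no such reduction, even if we allow any finite number of Borel coordinates and any well-posed It\^o equation.

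\begin{corollary}\label{cor:ito}
There are a Feller diffusion $Z$ on $\R^3$ and a starting point with the following properties.
\begin{enumerate}
\item[(a)] There are continuous functions $f_k\colon\R^3\to\R$, $k\in\N$, such that the processes $M^k:=f_k(Z)$ are continuous local martingales with $\langle M^k,M^l\rangle=\delta_{kl}A$, where $A_t\to\infty$.
\item[(b)] Let $N\in\N$, let $\Psi\colon\R^3\to\R^N$ be injective and Borel, and let $(\sigma_t)_{t\ge0}$ be a continuous increasing family of finite stopping times with $\sigma_0=0$ and $\sigma_t\to\infty$. Then $(\Psi(Z_{\sigma_t}))_{t\ge0}$ does not solve any It\^o equation on $\R^N$ with Borel coefficients for which uniqueness in law holds from its starting point.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Apply Theorem \ref{thm:three} to a sequence $X=(B^k)_{k\in\N}$ of independent Brownian motions on $E=\R^\N$, with $C=\{0\}$. Start $Z$ at a point of $\pi^{-1}(0)$, and let $f_k$ be a continuous extension of the $k$-th component of $\pi$. Let $(\mathscr F_t)$ be the filtration of $Z$ and $\tau_s:=\inf\{t:A_t>s\}$, so that $X_s=\pi(Z_{\tau_s})$.

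By the strong Markov property at $\tau_s$ and Theorem \ref{thm:three}(b), the $B^k$ are independent Brownian motions for the filtration $(\mathscr F_{\tau_s})$. Each $A_t$ is a stopping time for this filtration. By time change \cite[Section V.1]{ry}, the processes $M^k=B^k\circ A$ and $M^kM^l-\delta_{kl}A$ are continuous local martingales for a filtration containing $(\mathscr F_t)$. Since they are $(\mathscr F_t)$-adapted, (a) follows.

(b) Suppose that $Y_t:=\Psi(Z_{\sigma_t})$ solves such an equation. By uniqueness in law, every local martingale in the filtration of $Y$ is a stochastic integral with respect to the $N$-dimensional martingale part of $Y$, see \cite[Theorem III.4.29]{js}. Since $\Psi$ has a Borel inverse, the processes $M^k\circ\sigma$ are adapted to this filtration, and hence are continuous local martingales in it. So their brackets are absolutely continuous, and the matrix
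\[
\Big(\frac{d}{dt}\langle M^k\circ\sigma,M^l\circ\sigma\rangle_t\Big)_{k,l\le N+1}
\]
has rank at most $N$ almost everywhere. By (a), it equals $\frac{d}{dt}A_{\sigma_t}$ times the identity matrix. Thus $A\circ\sigma\equiv0$, which contradicts $A_{\sigma_t}\to\infty$.
\end{proof}

\subsection{Semigroups in the mixed topology and SPDEs}

Combining Theorems \ref{thm:closure} and \ref{thm:four}, we obtain the following description of the semigroups in Remark \ref{rem:basic}(a).

\begin{corollary}\label{cor:mixed}
Let $(P_t)_{t\ge0}$ be the $C_0$-semigroup on $(C_b(E),\tau_1^{\mathscr M})$ of a $C_b$-diffusion on a Polish space $E$, and let $C\subset E$ be nonempty and $\sigma$-compact. Then there are a closed set $K\subset\R^4$, a continuous map $\pi\colon K\to E$ with $C\subset\pi(K)$, and smooth Kolmogorov operators $L_n$ on $\R^4$ such that
\[
P_t\vp(\pi(z))=\lim_{n\to\infty}e^{tL_n}f(z)
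\]
uniformly on compact subsets of $[0,\infty)\times K$, whenever $\vp\in C_b(E)$ and $f\in C_b(\R^4)$ extends $\vp\circ\pi$.
\end{corollary}

\begin{proof}
Take $Z$, $K$ and $\pi$ from Theorem \ref{thm:four}, and apply Theorem \ref{thm:closure} to $Z$. Let $(t_n,z_n)\to(t,z)$ in $[0,\infty)\times K$. By Proposition \ref{prop:tk}, the diffusions generated by $L_n$ and started at $z_n$ converge in law to $\Q_z$. Hence $e^{t_nL_n}f(z_n)$ converges to the $\Q_z$-expectation of $f(Z_t)$, which is $P_t\vp(\pi(z))$. This implies uniform convergence on compact sets.
\end{proof}

As an example, consider the time-homogeneous SDEs of locally monotone type on a separable Hilbert space $H$ from \cite[Section 4.1]{gnr}, whose noise coefficient is Lipschitz in $H$. They include the stochastic 2D Navier--Stokes equations and stochastic porous media equations, see \cite{lr}. It is shown in \cite[Section 4.1]{gnr} that their solutions have the property in Remark \ref{rem:basic}(c). So Theorems \ref{thm:three} and \ref{thm:four} and Corollary \ref{cor:mixed} apply to them.

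In this case $\pi$ extends to a continuous map $\pi\colon\R^4\to H$ by Dugundji's theorem. Let $Z^n$ be the diffusion generated by $L_n$. For every $x\in C$ there is then a starting point in $\R^4$ from which $\pi(Z^n)$ converges in law, on $C([0,\infty);H)$, to the solution of the SPDE started at $x$. Neither $\pi$ nor the dimension depends on $n$.

\appendix
\section{The range of a planar semimartingale}\label{app}

L\'evy proved that the range of planar Brownian motion has Lebesgue measure zero, see \cite[Theorem 2.24]{mp}. For completeness, we deduce the extension used in Section \ref{sec:four}. We write $|F|$ for the Lebesgue measure of $F\subset\R^2$, and $F^r$ for its closed $r$-neighbourhood.

\begin{lemma}\label{lem:area}
The range of a continuous semimartingale $Y$ in $\R^2$ has Lebesgue measure zero a.s.
\end{lemma}

\begin{proof}
A continuous, strictly increasing time change does not alter the range. So, on an enlarged probability space, we may assume that $Y=\int\sigma\,dB+V$. Here $B$ is a planar Brownian motion, $\sigma$ is predictable with operator norm at most one, and $V$ is continuous and of finite variation. It suffices to consider the time interval $[0,1]$.

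Let $\delta,\eta\in(0,1)$. Choose an adapted dyadic step process $\sigma'$, of operator norm at most one, such that $N:=\int(\sigma-\sigma')\,dB$ satisfies $\E|N_1|^2\le\delta$. Divide $[0,1]$ into dyadic intervals $I=[a,a+h]$ on which $\sigma'$ is constant. Let $b_I$, $n_I$ and $v_I$ be the suprema over $t\in I$ of $|B_t-B_a|$, $|N_t-N_a|$ and $|V_t-V_a|$. Put $r_I:=n_I+v_I$ and $r:=\eta\sqrt h$. Then $Y(I)$ lies in the $r_I$-neighbourhood of the image of $B(I)$ under an affine contraction.

If $r_I\le r$, then $|Y(I)|\le16\,|B(I)^r|$, as one sees by taking a maximal $r$-separated subset of $B(I)$. If $r_I>r$, we use $|Y(I)|\le2\pi(b_I^2+r_I^2)$ and note that $b_I\le\sqrt h/\eta$ implies $b_I\le r_I/\eta^2$. In both cases,
\[
|Y(I)|\le16\,|B(I)^r|+2\pi b_I^2\,1_{\{b_I>\sqrt h/\eta\}}+8\pi\eta^{-4}(n_I^2+v_I^2).
\]
We sum over $I$ and let $h\to0$. Pathwise, $\sum_Iv_I^2\to0$. By Doob's inequality, $\E\sum_In_I^2\le4\delta$. With $b:=\sup_{t\le1}|B_t-B_0|$, Brownian scaling and Fatou's lemma give
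\[
\E\,|Y([0,1])|\le16\,\E\,|B([0,1])^\eta|+2\pi\,\E\big[b^21_{\{b>1/\eta\}}\big]+32\pi\eta^{-4}\delta .
\]
Let first $\delta\to0$ and then $\eta\to0$. The right hand side tends to zero by L\'evy's theorem and dominated convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{barlowevans}
M.~T. Barlow and S.~N. Evans.
Markov processes on vermiculated spaces.
In {\em Random walks and geometry}, pages 337--348. de Gruyter, Berlin, 2004.

\bibitem{bpy}
M.~T. Barlow, J.~Pitman, and M.~Yor.
On Walsh's Brownian motions.
In {\em S\'eminaire de Probabilit\'es XXIII}, Lecture Notes in Math. 1372, pages 275--293. Springer, Berlin, 1989.

\bibitem{br}
L.~Beznea and M.~R\"ockner.
From resolvents to c\`adl\`ag processes through compact excessive functions and applications to singular SDE on Hilbert spaces.
{\em Bull. Sci. Math.}, 135:844--870, 2011.

\bibitem{bs}
B.~B\"ottcher and R.~L. Schilling.
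Approximation of Feller processes by Markov chains with L\'evy increments.
{\em Stoch. Dyn.}, 9:71--80, 2009.

\bibitem{ces}
M.~Camar-Eddine and P.~Seppecher.
Closure of the set of diffusion functionals with respect to the Mosco-convergence.
{\em Math. Models Methods Appl. Sci.}, 12:1153--1176, 2002.

\bibitem{chenmurugan}
A.~Chen and M.~Murugan.
Bounding martingale dimension by spectral dimension.
{\em Preprint arXiv:2610.39312}, 2026.

\bibitem{cmr}
Z.-Q. Chen, Z.-M. Ma, and M.~R\"ockner.
Quasi-homeomorphisms of Dirichlet forms.
{\em Nagoya Math. J.}, 136:1--15, 1994.

\bibitem{courrege}
P.~Courr\`ege.
Sur la forme int\'egro-diff\'erentielle des op\'erateurs de $C_k^\infty$ dans $C$ satisfaisant au principe du maximum.
{\em S\'eminaire Brelot--Choquet--Deny}, 10, expos\'e 2, 1965/66.

\bibitem{darji}
U.~B. Darji and \'E.~Matheron.
Some universality results for dynamical systems.
{\em arXiv:1512.01266}, 2015.

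\bibitem{dynkin}
E.~B. Dynkin.
{\em Markov processes. Vols. I, II}.
Springer, Berlin, 1965.

\bibitem{engelking}
R.~Engelking.
{\em Dimension theory}.
North-Holland, Amsterdam, 1978.

\bibitem{ebm}
S.~Eriksson-Bique and M.~Murugan.
Martingale and analytic dimensions.
{\em Preprint arXiv:2609.38583}, 2026.

\bibitem{ek}
S.~N. Ethier and T.~G. Kurtz.
{\em Markov processes: characterization and convergence}.
Wiley, New York, 1986.

\bibitem{feller}
W.~Feller.
The general diffusion operator and positivity preserving semi-groups in one dimension.
{\em Ann. of Math. (2)}, 60:417--436, 1954.

\bibitem{gnr}
B.~Goldys, M.~Nendel, and M.~R\"ockner.
Operator semigroups in the mixed topology and the infinitesimal description of Markov processes.
{\em J. Differential Equations}, 412:23--86, 2024.

\bibitem{itomckean}
K.~It\^o and H.~P. McKean.
{\em Diffusion processes and their sample paths}.
Springer, Berlin, 1965.

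\bibitem{js}
J.~Jacod and A.~N. Shiryaev.
{\em Limit theorems for stochastic processes}.
Springer, Berlin, second edition, 2003.

\bibitem{kallenberg}
O.~Kallenberg.
{\em Foundations of modern probability}.
Springer, New York, second edition, 2002.

\bibitem{kolmogorov}
A.~N. Kolmogorov.
\"Uber die analytischen Methoden in der Wahrscheinlichkeitsrechnung.
{\em Math. Ann.}, 104:415--458, 1931.

\bibitem{lr}
W.~Liu and M.~R\"ockner.
{\em Stochastic partial differential equations: an introduction}.
Springer, Cham, 2015.

\bibitem{mp}
P.~M\"orters and Y.~Peres.
{\em Brownian motion}.
Cambridge University Press, Cambridge, 2010.

\bibitem{ray}
D.~Ray.
Resolvents, transition functions, and strongly Markovian processes.
{\em Ann. of Math. (2)}, 70:43--72, 1959.

\bibitem{ry}
D.~Revuz and M.~Yor.
{\em Continuous martingales and Brownian motion}.
Springer, Berlin, third edition, 1999.

\bibitem{satoueno}
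K.~Sato and T.~Ueno.
Multi-dimensional diffusion and the Markov process on the boundary.
{\em J. Math. Kyoto Univ.}, 4:529--605, 1965.

\bibitem{skorokhod}
A.~V. Skorokhod.
On local structure of continuous Markov processes.
{\em Teor. Veroyatnost. i Primenen.}, 11:381--423, 1966.

\end{thebibliography}

\end{document}
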